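\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

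\begin{document}

\title{Ground states of compact groups\\ and the Lieb--Wehrl conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(\pi,\cH)$ be an irreducible unitary representation of a compact connected group~$G$. A unit vector $v$ is called coherent if it is a non-degenerate ground state for some one-parameter group of automorphisms of~$G$. The Husimi function of a unit vector $\psi$ is $Q_\psi(g)=|\la\pi(g)v,\psi\ra|^2$, and the Lieb--Wehrl conjecture asserts that it is most concentrated when $\psi$ is itself coherent. Lieb and Solovej proved this for $\SU_2$ and for the symmetric powers of~$\SU_n$.

In this paper we prove: (1) for all $G$ and $\pi$, the coherent vectors are the only minimizers of the Wehrl entropy, with an explicit remainder term; (2) for all $G$ and $\pi$, they are extremal for the moments of $Q_\psi$ of every real order; (3) they maximize $\int\Phi(Q_\psi)$ for every convex function $\Phi$ if the highest weight is proportional to the anticanonical weight of its flag manifold, and in particular for all multiples of fundamental weights. The method is a maximum principle on the orbits of the complexified group.
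\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}

Let $G$ be a compact connected group with normalized Haar measure $dg$, and let $(\pi,\cH)$ be an irreducible unitary representation of dimension $d>1$. A continuous homomorphism $\alpha\colon\R\to\Aut(G)$ is implemented on $\cH$ by a unitary group $e^{itH}$, which is unique if the least eigenvalue of $H$ is~$0$. Neeb and Russo \cite{NR24} show that $\pi$ is determined by the action of the fixed point group of $\alpha$ on the {\it minimal energy space} $\cH^0=\ker H$. When $\cH^0$ is a line, this is the Cartan--Weyl classification. We call a unit vector {\it coherent} if it spans such a line for some~$\alpha$. Up to phase, the coherent vectors form a single orbit, that of a highest weight vector. The same orbits underlie holomorphic induction for non-compact and infinite dimensional groups (\cite[Ch.~XV]{Ne00}, \cite{Ni23}).

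Ground states thus govern the classification, and one would like to know what distinguishes them analytically from all other vectors. The expected answer goes back to Wehrl \cite{We79} and Lieb \cite{Li78}. Fix a coherent vector $v$. For a unit vector $\psi$, define the {\it Husimi function} and the {\it Wehrl entropy} by
\[ Q_\psi(g):=|\la\pi(g)v,\psi\ra|^2\quad\text{and}\quad S(\psi):=-d\int_G Q_\psi\log Q_\psi\,dg. \]
By Schur orthogonality, $d\cdot Q_\psi$ is a probability density. The {\it Lieb--Wehrl conjecture} asserts that $S(\psi)\geq S(v)$. In the strong form studied by Lieb and Solovej, it asserts that
\begin{equation}\label{eq:LW}
\int_G\Phi(Q_\psi)\,dg\leq\int_G\Phi(Q_v)\,dg \tag{LW}
\end{equation}
for every convex function $\Phi$. The following cases have been treated:
\begin{itemize}
\item For the Heisenberg group, Lieb \cite{Li78} proved the inequalities for the entropy and for powers, and he conjectured the entropy inequality for $\SU_2$.
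\item After partial results of Schupp \cite{Sc99} and Bodmann \cite{Bo04}, Lieb and Solovej proved \eqref{eq:LW} for $\SU_2$ in \cite{LS14}, and for the symmetric powers of the defining representation of $\SU_n$ in \cite{LS16}. Equality and stability for the latter are studied in \cite{NRT24}.
\item Kulikov \cite{Ku22} treated the discrete series of $\SU_{1,1}$ by means of the isoperimetric inequality. His method also applies to the sphere and the plane (\cite{Fr23}, \cite{KNOT22}).
\item For general compact groups, Sugita \cite{Su02} proved \eqref{eq:LW} for $\Phi(x)=x^n$, $n\in\N$. This does not imply the entropy inequality.
\end{itemize}
For compact groups we know of no earlier proof of the entropy inequality, apart from these cases and those which reduce to them.

To state our results, let $\lambda$ be the highest weight of $\pi$, let $R^+$ be the set of positive roots and let $\rho$ be their half sum. We write $\mu(\psi)$ for the momentum of $\psi$. It satisfies $|\mu(\psi)|\leq|\lambda|$, with equality precisely for coherent vectors (Lemma~\ref{lem:coh}).

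\begin{thm}[Entropy Theorem]\label{thm:A}
For every irreducible representation as above and every unit vector $\psi$,
\[ S(\psi)\geq\sum_{\beta\in R^+}\frac{(\lambda,\beta)}{(\lambda+\rho,\beta)}+\frac{|\lambda|^2-|\mu(\psi)|^2}{2(\lambda,\lambda+2\rho)}. \]
The sum equals $S(v)$. In particular, the minimizers of $S$ are exactly the coherent vectors.
\end{thm}

We put
\[ m(p):=\prod_{\beta\in R^+}\frac{(\rho,\beta)}{(p\lambda+\rho,\beta)}\quad\text{for}\quad p>p_0:=-\min_{(\lambda,\beta)>0}\frac{(\rho,\beta)}{(\lambda,\beta)}. \]

\begin{thm}[Moment Theorem]\label{thm:B}
For every irreducible representation as above and every unit vector $\psi$,
\[ \int_GQ_\psi^p\,dg\leq m(p)\ \text{ if } p>1\text{ or }p_0<p<0,\qquad \int_GQ_\psi^p\,dg\geq m(p)\ \text{ if }0<p<1. \]
In each case equality holds if and only if $\psi$ is coherent.
\end{thm}

Let $2\rho_\lambda$ be the sum of the positive roots which are not orthogonal to $\lambda$. This is the weight of the anticanonical bundle of the flag manifold of $\lambda$. We call $\lambda$ {\it anticanonical} if it is a multiple of $\rho_\lambda$. All multiples of a fundamental weight and all multiples of $\rho$ have this property.

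\begin{thm}[Majorization Theorem]\label{thm:C}
Suppose that, on each simple factor, $\lambda$ is zero or anticanonical. Then \eqref{eq:LW} holds for every convex function $\Phi\colon(0,\infty)\to\R$. If $\Phi$ is strictly convex and the right hand side is finite, then equality holds only for coherent vectors.
\end{thm}

This contains the theorems of Lieb and Solovej for $\SU_2$ and $\SU_n$, with a new proof. It also covers exterior powers, spin representations and adjoint representations. For the remaining weights we obtain \eqref{eq:LW} for a large cone of convex functions (Theorem~\ref{thm:conv}), but we do not prove it for all of them.

Our method is to examine a maximizer $\psi$ along its orbit under the complexified group. The trace of the second variation in these directions can be computed from the Casimir element. Its sign then forces $|\mu(\psi)|=|\lambda|$. Identifying extremizers by summing second variations over directions supplied by a symmetry group is an idea used by Frank and Lieb \cite{FL12} for Sobolev inequalities. The Laplacian which occurs in our argument also appears in the theory of continuous measurements, where the associated diffusion is known to drive states to the coherent orbit (\cite{KK08}, \cite{JC23}).

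The paper is organized as follows. In Section~\ref{sec:2} we recall the basic properties of coherent vectors and derive two integral identities from the Casimir element. These suffice for Theorem~\ref{thm:A}, which is proved by elementary means in Section~\ref{sec:3}. For a general convex function the second variation contains an additional term. In Section~\ref{sec:4} we show that it is harmless under a Bernstein type condition. This condition is verified in Section~\ref{sec:5} with a theorem of Berndtsson, which is recalled in Appendix~\ref{app:A}. Section~\ref{sec:6} contains the proofs of Theorems~\ref{thm:B} and~\ref{thm:C}, and some examples. Up to this point $G$ is a semisimple Lie group. The passage to general compact connected groups is made in Section~\ref{sec:7}.

\subsection*{Notation}
\begin{itemize}
\item In Sections~\ref{sec:2}--\ref{sec:6}, $G$ is a simply connected compact Lie group with Lie algebra $\g$. We write $g\psi$ and $Z\psi$ for the actions of $g\in G$ and $Z\in U(\g_\C)$. Scalar products on $\cH$ are linear in the second argument.
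\item The elements of $\fp:=i\g$ act by hermitian operators, and $Z\mapsto Z^*$ is the antilinear involution of $\g_\C$ fixing $\fp$. We fix an invariant scalar product $(\cdot,\cdot)$ on $\fp$, extended bilinearly to $\g_\C$, and an orthonormal basis $(X_a)$ of $\fp$.
\item A {\it chamber} is a choice of a maximal abelian subspace $\fa\subseteq\fp$ and a positive system $R^+$. Roots and weights are considered as elements of $\fa$. Every $X\in\fp$ is dominant for some chamber. The symbols $\lambda$ and $\rho$ refer to the chamber in use. The numbers
\[ \Lambda:=|\lambda|\quad\text{and}\quad C:=(\lambda,\lambda+2\rho)>\Lambda^2 \]
do not depend on it.
\item Given a chamber, $(H_j)$ is an orthonormal basis of $\fa$. The root vectors $E_\beta$, $\beta\in R^+$, satisfy $(E_\beta,E_\beta^*)=1$, so that $[E_\beta,E_\beta^*]=\beta$. Then
\begin{equation}\label{eq:tensor}
\sum_aX_a\otimes X_a=\sum_jH_j\otimes H_j+\sum_{\beta\in R^+}(E_\beta\otimes E_\beta^*+E_\beta^*\otimes E_\beta),
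\end{equation}
and on $\cH$ we have
\begin{equation}\label{eq:cas}
C\cdot\mathbf 1=\sum_aX_a^2=\sum_jH_j^2+2\sum_{\beta\in R^+}E_\beta^*E_\beta+2\rho.
\end{equation}
\item For $X\in\fp$, the largest eigenvalue of $X$ on $\cH$ is denoted $b(X)$. If $X$ is dominant, then $b(X)=(\lambda,X)$. Hence $b(X)\leq\Lambda|X|$ for all $X$.
\end{itemize}

\section{Generalities on coherent vectors}\label{sec:2}

Subsection~\ref{subsec:2.1} collects known facts on coherent vectors. In Subsection~\ref{subsec:2.2} we derive the identities on which all later arguments rest.

\subsection{Ground states and their momenta}\label{subsec:2.1}

For $\psi\neq0$, the {\it momentum} $\mu(\psi)\in\fp$ is defined by $(\mu(\psi),X)=\la\psi,X\psi\ra/\|\psi\|^2$. The characterization (c) below is due to Delbourgo and Fox \cite{DF77}.

\begin{lem}\label{lem:coh}
For a unit vector $\psi$ we have $|\mu(\psi)|\leq\Lambda$, and the following are equivalent:
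\begin{itemize}
\item[\rm(a)] $\psi$ is coherent.
\item[\rm(b)] $\psi$ is a highest weight vector for some chamber.
\item[\rm(c)] $|\mu(\psi)|=\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Since $G$ is semisimple, every $\alpha$ is inner. So the minimal energy spaces are the top eigenspaces of the elements $X\in\fp$. Such a space contains a highest weight vector for any chamber in which $X$ is dominant, and it is a line if $X$ is regular. This shows that (a) and (b) are equivalent.

Choose a chamber in which $\mu:=\mu(\psi)$ is dominant. Then
\[ |\mu|^2=\la\psi,\mu\psi\ra\leq(\lambda,\mu)\leq\Lambda|\mu|. \]
If $|\mu|=\Lambda$, then $\mu=\lambda$, and $\psi$ lies in the top eigenspace of the operator $\lambda$. This is the highest weight line, because all weights have length at most $\Lambda$. Conversely, a highest weight vector has momentum~$\lambda$.
\end{proof}

All chambers are conjugate, so that the coherent vectors are the multiples of the vectors $gv$ by phases. In particular, a unit vector $\psi$ is coherent if and only if $\max Q_\psi=1$.

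\begin{lem}\label{lem:mom}
We have $\int_GQ_v^p\,dg=m(p)$ for $p>p_0$, and $S(v)=\sum_{\beta\in R^+}(\lambda,\beta)/(\lambda+\rho,\beta)$.
\end{lem}

\begin{proof}
For $p\in\N$, the vector $v^{\otimes p}$ generates the irreducible representation with highest weight $p\lambda$. So the first formula follows in this case from Schur orthogonality and Weyl's dimension formula. If $(U_\beta)_{\beta\in R^+}$ are independent random variables, uniform on $[0,1]$, then $\prod_\beta U_\beta^{(\lambda,\beta)/(\rho,\beta)}$ has the $p$th moment $m(p)$ for every $p>p_0$. This variable and $Q_v$ are bounded and have the same moments of integral order, hence the same distribution. Finally, for every unit vector $\psi$,
\begin{equation}\label{eq:deriv}
S(\psi)=-\frac{d}{dp}\Big|_{p=1}\log\int_GQ_\psi^p\,dg.
\end{equation}
For $\psi=v$ this yields the second formula.
\end{proof}

\subsection{Logarithmic derivatives and the Casimir element}\label{subsec:2.2}

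For any $\psi\in\cH$ we put $F_\psi(g):=\la gv,\psi\ra$, $Q_\psi:=|F_\psi|^2$ and $f_\psi:=\log Q_\psi$. For $\psi\neq0$, the zero set of the analytic function $F_\psi$ is a null set. On its complement we define
\[ \xi_\phi:=\frac{F_\phi}{F_\psi}\quad(\phi\in\cH)\qquad\text{and}\qquad\xi_Z:=\frac{F_{Z\psi}}{F_\psi}\quad(Z\in U(\g_\C)). \]
If $h\colon\R\to\R$ is smooth and vanishes near $-\infty$, we abbreviate
\[ h[u]:=\int_Gh(f_\psi(g))\,u(g)\,dg. \]
The dependence on $\psi$ is suppressed in this notation. The integrand vanishes near the zeros of $F_\psi$, so the poles of the functions $\xi_\phi$ cause no difficulty.

We call a smooth function $\Psi\colon\R\to\R$ {\it admissible} if it is constant near $-\infty$. Then
\[ A_\Psi(\psi):=\int_G\Psi(f_\psi)\,dg \]
is a smooth function on $\cH$, invariant under $G$ and under multiplication by phases. From $f_{\psi+z\phi}=f_\psi+\log|1+z\xi_\phi|^2$ we obtain, at $z=0$,
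\begin{equation}\label{eq:var}
\partial_zA_\Psi(\psi+z\phi)=\Psi'[\xi_\phi]\quad\text{and}\quad\partial_z\partial_{\bar z}A_\Psi(\psi+z\phi)=\Psi''[|\xi_\phi|^2].
\end{equation}

\begin{lem}\label{lem:xi}
Let $\psi\neq0$ and let $\Psi$ be admissible. Then the following assertions hold:
\begin{itemize}
\item[\rm(i)] $\sum_a\xi_{X_a}^2=\Lambda^2$.
\item[\rm(ii)] $\Psi'[\xi_X]$ is real for $X\in\fp$.
\item[\rm(iii)] $\Psi''[|\xi_Z|^2]=(\Psi''-\Psi')[\xi_Z\xi_{Z^*}]+\Psi'[\xi_{Z^*Z}]$ for $Z\in\g_\C$.
\end{itemize}
\end{lem}

\begin{proof}
(i) is Kostant's quadratic relation. By \eqref{eq:tensor}, the hermitian operator $\sum_aX_a\otimes X_a$ acts on $v\otimes v$ by $\Lambda^2$. It is invariant, so the same holds for $gv\otimes gv$. Pairing with $\psi\otimes\psi$ gives $\sum_aF_{X_a\psi}^2=\Lambda^2F_\psi^2$.

(ii) The constant function $t\mapsto A_\Psi(e^{itX}\psi)$ has the derivative $-2\Im\Psi'[\xi_X]$ at~$0$.

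(iii) By (ii), we have $\overline{\Psi'[\xi_Z]}=\Psi'[\xi_{Z^*}]$ for every $\psi$. Replace $\psi$ by $\psi+zZ\psi$ and apply $\partial_z$ at $z=0$. Then
\[ \partial_zf_\psi=\xi_Z,\qquad\partial_z\overline{\xi_Z}=0,\qquad\partial_z\xi_{Z^*}=\xi_{Z^*Z}-\xi_{Z^*}\xi_Z, \]
and the assertion follows.
\end{proof}

Every smooth $h$ vanishing near $-\infty$ is the derivative of an admissible function. By (ii), there is therefore a vector $h[\xi]\in\fp$ with
\[ (h[\xi],Z)=h[\xi_Z]\quad\text{for}\quad Z\in\g_\C. \]
Given a chamber and $\eta\in\fp$, we put
\[ |\xi-\eta|_+^2:=\sum_j|\xi_{H_j}-(\eta,H_j)|^2+2\sum_{\beta\in R^+}|\xi_{E_\beta}-(\eta,E_\beta)|^2. \]
By \eqref{eq:tensor}, for $\eta,\zeta\in\fp$ we have
\begin{equation}\label{eq:pars}
\sum_j(\eta,H_j)(\zeta,H_j)+2\sum_{\beta\in R^+}\Re\big((\eta,E_\beta)\overline{(\zeta,E_\beta)}\big)=(\eta,\zeta).
\end{equation}
This implies
\begin{equation}\label{eq:expand}
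h[|\xi-\eta|_+^2]=h[|\xi|_+^2]-2(\eta,h[\xi])+|\eta|^2h[1].
\end{equation}

\begin{prop}[Casimir identities]\label{prop:cas}
For $\psi\neq0$, an admissible function $\Psi$ and any chamber,
\begin{align}
\sum_a\Psi''[|\xi_{X_a}|^2]&=\Lambda^2\Psi''[1]+2(\lambda,\rho)\Psi'[1],\label{eq:cas1}\\
\Psi''[|\xi|_+^2]&=\Lambda^2\Psi''[1]+2(\lambda,\rho)\Psi'[1]-2(\rho,\Psi'[\xi]).\label{eq:cas2}
\end{align}
\end{prop}

\begin{proof}
Sum Lemma~\ref{lem:xi}(iii) over $Z=X_a$. By Lemma~\ref{lem:xi}(i) and \eqref{eq:cas}, the right hand sides add up to $\Lambda^2(\Psi''-\Psi')[1]+C\,\Psi'[1]$. This is \eqref{eq:cas1}.

For \eqref{eq:cas2}, sum over $Z=H_j$ with weight $1$ and over $Z=E_\beta$ with weight $2$. By \eqref{eq:tensor}, the products $\xi_Z\xi_{Z^*}$ again add up to $\Lambda^2$. By \eqref{eq:cas}, the functions $\xi_{Z^*Z}$ add up to $C-2\xi_\rho$.
\end{proof}

\section{The entropy inequality}\label{sec:3}

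In this section we prove Theorem~\ref{thm:A} and the case $p>1$ of Theorem~\ref{thm:B}. For a $G$-invariant $C^2$-function $u$ on an open subset of $\cH$, we put
\[ \nabla u(\psi):=\sum_a\frac{d}{dt}\Big|_{t=0}u(e^{tX_a/2}\psi)\,X_a,\qquad\Delta u(\psi):=\sum_a\frac{d^2}{dt^2}\Big|_{t=0}u(e^{tX_a/2}\psi). \]
At a local maximum we have $\nabla u=0$ and $\Delta u\leq0$. Since $u(e^{zX_a}\psi)$ depends only on $\Re z$, the $a$th summand of $\Delta u$ equals $\partial_z\partial_{\bar z}u(e^{zX_a}\psi)$ at $z=0$. It is thus the Levi form of $u$ in the direction $X_a\psi$.

We apply these operators to the functions
\[ N(\psi):=\|\psi\|^2,\qquad N_p(\psi):=\int_GQ_\psi^p\,dg,\qquad\delta(\psi):=\Lambda^2-|\mu(\psi)|^2. \]

\begin{lem}\label{lem:lap}
On $\cH\setminus\{0\}$ the following assertions hold:
\begin{itemize}
\item[\rm(i)] $\nabla\log N=\mu$ and $\Delta\log N=C-|\mu|^2$.
\item[\rm(ii)] For $p>1$, the function $N_p$ is $C^2$, and $\Delta N_p=\big(p^2\Lambda^2+2p(\lambda,\rho)\big)N_p$.
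\item[\rm(iii)] Where $\delta>0$, we have $\Delta\log\delta\geq-2(C-|\mu|^2)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) follows from $N(e^{tX/2}\psi)=\la\psi,e^{tX}\psi\ra$ and \eqref{eq:cas}.

(ii) The function $|w|^{2p}$ is $C^2$ on $\C$. Hence $N_p$ is $C^2$ and
\[ \Delta N_p=p^2\sum_a\int_GQ_\psi^{p-1}|F_{X_a\psi}|^2\,dg. \]
Choose a smooth function $\theta$ which is $0$ near $-\infty$ and $1$ near $+\infty$, and apply \eqref{eq:cas1} to $\Psi_n(s)=\theta(s+n)e^{ps}$. All integrands are bounded uniformly in $n$, so that the assertion follows for $n\to\infty$.

(iii) We have $\delta N^2=\la\psi\otimes\psi,B(\psi\otimes\psi)\ra$ for $B:=\Lambda^2-\sum_aX_a\otimes X_a$. This operator commutes with the diagonal action. On a component of $\cH\otimes\cH$ with highest weight $\sigma$, it acts by
\[ \tfrac12\big((2\lambda,2\lambda+2\rho)-(\sigma,\sigma+2\rho)\big)\geq0. \]
With $w:=B^{1/2}(\psi\otimes\psi)$ we therefore obtain
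\[ (\delta N^2)(e^{tX/2}\psi)=\la w,e^{t(X\otimes1+1\otimes X)}w\ra, \]
which is a log-convex function of $t$. So $\Delta\log(\delta N^2)\geq0$, and (iii) follows from (i).
\end{proof}

\begin{thm}\label{thm:stab}
For $p>1$ and every unit vector $\psi$,
\[ \int_GQ_\psi^p\,dg\leq m(p)\exp\Big(-\frac{p-1}{2pC}\,\delta(\psi)\Big). \]
\end{thm}

\begin{proof}
Put $\kappa:=(p-1)/(2pC)$, so that $\kappa\delta\leq\frac12$. The function
\[ u:=\log N_p-p\log N+\kappa\delta \]
is homogeneous of degree $0$. It therefore attains its maximum at some unit vector $\psi$. We claim that $\delta(\psi)=0$. Then $\psi$ is coherent, $\max u=\log m(p)$ by Lemma~\ref{lem:mom}, and the theorem follows.

Suppose that $\delta(\psi)>0$ and put $w:=\nabla\log\delta(\psi)$. From $\nabla u=0$ we obtain $\nabla\log N_p=p\mu-\kappa\delta w$. Lemma~\ref{lem:lap} now gives, at $\psi$,
\begin{align*}
\Delta\log N_p&=p^2\Lambda^2+2p(\lambda,\rho)-|p\mu-\kappa\delta w|^2,\\
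\Delta\delta&=\delta\,(\Delta\log\delta+|w|^2)\geq\delta\,(|w|^2-2C+2|\mu|^2).
\end{align*}
Together with $\Delta\log N=C-|\mu|^2$, this leads to
\[ \Delta u\geq p(p-1)\delta+\kappa\delta\big(2p(\mu,w)+(1-\kappa\delta)|w|^2-2C+2|\mu|^2\big). \]
We have $2p(\mu,w)+\frac12|w|^2\geq-2p^2|\mu|^2$ and $|\mu|^2<C$. Hence the expression in parentheses is larger than $-2p^2C$. Since $2p^2C\kappa=p(p-1)$, we find $\Delta u>0$, which is impossible at a maximum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $p=1$, both sides in Theorem~\ref{thm:stab} equal $1/d$. Take logarithms and compare the right derivatives at $p=1$. By \eqref{eq:deriv}, the result is $S(\psi)\geq S(v)+\delta(\psi)/(2C)$. The remaining assertions follow from Lemmas~\ref{lem:coh} and~\ref{lem:mom}.
\end{proof}

\begin{rem}
Without the remainder term, that is, for $\kappa=0$, the argument reduces to one identity. At a critical point of $N_p/N^p$ we have $\Delta\log(N_p/N^p)=p(p-1)\delta$. So every local maximum of $N_p$ on the unit sphere is coherent.
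\end{rem}

\section{A maximum principle for convex functionals}\label{sec:4}

For powers, the first variation determines every term in the trace of the second. For a general convex function one term remains. We isolate the estimate which controls it. It resembles Bernstein's inequality for trigonometric polynomials, with $\Lambda$ in the role of the degree.

\begin{defn}\label{def:B}
Let $\nu\colon\R\to[0,\infty)$ be smooth and vanish near $-\infty$. We say that $\nu$ satisfies the {\it Bernstein condition} if
\begin{equation}\label{eq:B}
|\nu[\xi]|\leq\Lambda\,\nu[1]\quad\text{for all}\quad\psi\neq0.\tag{B}
\end{equation}
\end{defn}

\begin{rem}\label{rem:closed}
Rescaling $\psi$ adds a constant to $f_\psi$ and does not change the functions $\xi_Z$. So \eqref{eq:B} is invariant under translations of $\nu$. By the triangle inequality, it is preserved under convolution with non-negative continuous functions vanishing near $-\infty$. It also passes to locally uniform limits of functions vanishing on a common left half line. Indeed, $f_\psi$ is bounded above, and each $\xi_Z$ is bounded on the sets $\{f_\psi\geq s\}$.
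\end{rem}

\begin{thm}[Maximum principle]\label{thm:max}
Let $\Phi\colon[0,\infty)\to\R$ be a smooth convex function which vanishes near $0$. If $\nu(s):=e^{2s}\Phi''(e^s)$ satisfies \eqref{eq:B}, then \eqref{eq:LW} holds for all unit vectors~$\psi$.
\end{thm}

\begin{proof}
The function $\Psi(s):=\Phi(e^s)$ is admissible, and $\nu=\Psi''-\Psi'$. Let $\psi$ maximize $A_\Psi$ on the unit sphere and write $\mu=\mu(\psi)$. For $\phi\perp\psi$, the function
\[ z\mapsto\int_G\Psi\big(f_\psi+\log|1+z\xi_\phi|^2-\log(1+|z|^2\|\phi\|^2)\big)\,dg \]
is the value of $A_\Psi$ on the normalization of $\psi+z\phi$. So it has a maximum at $z=0$. Applying $\partial_z$ and $\partial_z\partial_{\bar z}$, we find
\begin{equation}\label{eq:EL}
\Psi'[\xi_\phi]=0\quad\text{and}\quad\Psi''[|\xi_\phi|^2]\leq\|\phi\|^2\,\Psi'[1].
\end{equation}

We use this for $\phi_a:=X_a\psi-(\mu,X_a)\psi$. These vectors are orthogonal to $\psi$, and $\sum_a\|\phi_a\|^2=C-|\mu|^2$. The first relation in \eqref{eq:EL} says that $\Psi'[\xi]=\Psi'[1]\,\mu$. With \eqref{eq:cas1} and $\Psi''=\nu+\Psi'$ we obtain
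\begin{align*}
\sum_a\Psi''[|\xi_{\phi_a}|^2]&=\Lambda^2\nu[1]+C\,\Psi'[1]-2(\mu,\Psi''[\xi])+|\mu|^2\Psi''[1]\\
&=(\Lambda^2+|\mu|^2)\,\nu[1]-2(\mu,\nu[\xi])+(C-|\mu|^2)\,\Psi'[1].
\end{align*}
The second relation in \eqref{eq:EL}, together with \eqref{eq:B}, therefore implies
\[ 0\geq(\Lambda^2+|\mu|^2)\,\nu[1]-2(\mu,\nu[\xi])\geq(\Lambda-|\mu|)^2\,\nu[1]. \]
If $\nu[1]>0$, then $\psi$ is coherent by Lemma~\ref{lem:coh}. If $\nu[1]=0$, then $\Phi$ is affine on the interval $Q_\psi(G)$. In this case $A_\Psi(\psi)=\Phi(1/d)\leq A_\Psi(v)$ by Jensen's inequality. So the maximum of $A_\Psi$ is always attained at $v$.
\end{proof}

\section{Complex geometric aspects}\label{sec:5}

We now verify the Bernstein condition. The input is a plurisubharmonic function on $\cH$ which comes from the positivity of the Ricci curvature of flag manifolds (Subsection~\ref{subsec:5.1}). Its first derivative gives \eqref{eq:B} for functions which do not decay too fast. For anticanonical weights, its second derivative gives \eqref{eq:B} for all functions (Subsection~\ref{subsec:5.2}).

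Let $2\rho_0:=2\rho-2\rho_\lambda$ be the sum of the positive roots orthogonal to $\lambda$, and let $\beta$ be a simple root. If $(\lambda,\beta)=0$, then $(\rho_\lambda,\beta)=0$. If $(\lambda,\beta)>0$, then $(\rho_0,\beta)\leq0$, so that $(\rho_\lambda,\beta)\geq(\rho,\beta)$. Hence the number
\begin{equation}\label{eq:c}
c:=\max\{t\in\R: 2\rho_\lambda-t\lambda\text{ is dominant}\}\quad\text{satisfies}\quad c\geq2|p_0|.
\end{equation}
The weight $\lambda$ is anticanonical if and only if $2\rho_\lambda=c\lambda$.

\subsection{A plurisubharmonic function}\label{subsec:5.1}

Let $\chi\colon\R\to\R$ be a smooth convex function which vanishes near $-\infty$ and satisfies $\chi'\leq c$. We put
\[ \Psi:=e^{-\chi}\qquad\text{and}\qquad\iota:=-\Psi'=\chi'e^{-\chi}. \]
Then $\Psi$ is admissible and $0\leq\iota\leq c\Psi$.

\begin{prop}\label{prop:psh}
The function $\ell:=-\log A_\Psi$ is plurisubharmonic on $\cH$.
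\end{prop}

\begin{proof}
Let $M\subseteq\mathbb P(\cH^*)$ be the $G$-orbit of the functional $\la v,\cdot\ra$. This is a flag manifold, hence a Fano manifold. Each $\psi\in\cH$ defines a holomorphic section of $\mathcal O(1)$ with squared norm $Q_\psi$, and Haar measure induces the invariant volume form on $M$.

We use the standard description of invariant forms on $M$ (\cite[Ch.~8]{Be87}). There is a linear map $\kappa\mapsto\omega_\kappa$ from the elements $\kappa\in\fa$ which are orthogonal to all roots in $\lambda^\perp$ to the closed invariant $(1,1)$-forms. It satisfies $\omega_\kappa\geq0$ for dominant $\kappa$. The curvature of $\mathcal O(1)$ is $\omega_\lambda$, and the Ricci form of the invariant volume is $\omega_{2\rho_\lambda}$.

Consider $f(\psi,x):=f_\psi(x)$ as a function on $\cH\times M$. Where it is finite, $i\partial\bar\partial f=-\omega_\lambda$. The function $\chi(f)$ vanishes near the remaining points, so it is smooth. We have
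\[ \omega_{2\rho_\lambda}+i\partial\bar\partial\chi(f)=\omega_{2\rho_\lambda-c\lambda}+(c-\chi'(f))\,\omega_\lambda+\chi''(f)\,i\partial f\wedge\bar\partial f\geq0. \]
Now apply Theorem~\ref{thm:bern} on each complex affine line in $\cH$.
\end{proof}

\begin{lem}\label{lem:first}
For $\psi\neq0$ and $X\in\fp$ we have $(\iota[\xi],X)\leq b(X)\,\iota[1]$. In particular, $\iota$ satisfies \eqref{eq:B}.
\end{lem}

\begin{proof}
Put $Y:=X-b(X)\mathbf 1\leq0$. The function $z\mapsto\ell(e^{zY}\psi)$ is subharmonic and independent of $\Im z$. Hence $t\mapsto\ell(e^{tY/2}\psi)$ is convex. It is bounded for $t\geq0$, so its derivative at $0$ is at most $0$. By \eqref{eq:var}, this derivative equals $\iota[\xi_X-b(X)]/A_\Psi(\psi)$. The last assertion follows with $X=\iota[\xi]$ and $b(X)\leq\Lambda|X|$.
\end{proof}

\subsection{Anticanonical weights}\label{subsec:5.2}

The next proposition is the key to Theorem~\ref{thm:C}. Its point is that the function $\nu$ can be concentrated in an arbitrarily short interval.

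\begin{prop}\label{prop:second}
If $2\rho_\lambda=c\lambda$, then the function
\[ \nu:=-\Psi''-c\Psi'=\big(\chi''+\chi'(c-\chi')\big)e^{-\chi}\geq0 \]
satisfies \eqref{eq:B}.
\end{prop}

\begin{proof}
Fix $\psi$. We may assume that $\nu[1]>0$. Since $\chi'\geq0$, its zeros are also zeros of $\chi''$, hence of $\nu$. Therefore $\iota[1]>0$. We put
\[ \eta:=\frac{\nu[\xi]}{\nu[1]}\quad\text{and}\quad\zeta:=\frac{\iota[\xi]}{\iota[1]}, \]
and we choose a chamber in which $\zeta$ is dominant. We have to show that $|\eta|\leq\Lambda$.

By \eqref{eq:var} and $-\Psi''=\nu-c\iota$, the non-negativity of the Levi form of $\ell$ means that
\[ (\nu-c\iota)[|\xi_\phi|^2]+\frac{|\iota[\xi_\phi]|^2}{A_\Psi(\psi)}\geq0\quad\text{for}\quad\phi\in\cH. \]
Here $1/A_\Psi(\psi)\leq c/\iota[1]$, because $\iota\leq c\Psi$. We insert $\phi=Z\psi-(\eta,Z)\psi$, for which $\iota[\xi_\phi]=\iota[1]\,(\zeta-\eta,Z)$. Then we sum over $Z=H_j$ with weight $1$ and over $Z=E_\beta$ with weight $2$. In view of \eqref{eq:pars}, the result is
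\begin{equation}\label{eq:sum}
0\leq(\nu-c\iota)[|\xi-\eta|_+^2]+c\,\iota[1]\,|\zeta-\eta|^2.
\end{equation}
The Casimir identity \eqref{eq:cas2} reads
\[ (\nu-c\iota)[|\xi|_+^2]=\Lambda^2\big(\nu[1]-c\,\iota[1]\big)+2\,\iota[1]\,(\rho,\lambda-\zeta). \]
We expand \eqref{eq:sum} with \eqref{eq:expand} and insert this identity. The terms in $(\eta,\zeta)$ and $\iota[1]|\eta|^2$ cancel, and we are left with
\begin{equation}\label{eq:key}
0\leq\nu[1]\,(\Lambda^2-|\eta|^2)+\iota[1]\,\big(2(\rho,\lambda-\zeta)-c\Lambda^2+c|\zeta|^2\big).
\end{equation}

It remains to see that the second summand is not positive. We have $2\rho=c\lambda+2\rho_0$ and $(\rho_0,\lambda)=0$. Since $\zeta$ is dominant, $(\rho_0,\zeta)\geq0$. Hence
\[ 2(\rho,\lambda-\zeta)\leq c\Lambda^2-c(\lambda,\zeta). \]
Lemma~\ref{lem:first} with $X=\zeta$ gives $|\zeta|^2\leq b(\zeta)=(\lambda,\zeta)$. So the second summand in \eqref{eq:key} is at most $0$, and $|\eta|\leq\Lambda$.
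\end{proof}

\begin{cor}\label{cor:B}
Let $\nu\colon\R\to[0,\infty)$ be smooth and vanish near $-\infty$. Then $\nu$ satisfies \eqref{eq:B} in each of the following cases:
\begin{itemize}
\item[\rm(a)] The function $e^{cs}\nu(s)$ is non-decreasing.
\item[\rm(b)] The weight $\lambda$ is anticanonical.
\end{itemize}
\end{cor}

\begin{proof}
Choose functions $\chi_n$ as in Subsection~\ref{subsec:5.1} with $\chi_n=0$ on $(-\infty,0]$ and $\chi_n'=c$ on $[1/n,\infty)$. Let $\Psi_n$, $\iota_n$ and $\nu_n$ be the associated functions.

(a) We have $\iota_n/c\to k$ in $L^1(\R)$, where $k(s)=e^{-cs}$ for $s>0$ and $k(s)=0$ otherwise. Further, $\nu=(\nu'+c\nu)*k$ and $\nu'+c\nu\geq0$. So $\nu$ is the locally uniform limit of $(\nu'+c\nu)*\iota_n/c$. Now use Lemma~\ref{lem:first} and Remark~\ref{rem:closed}.

(b) The function $\nu_n=-(\Psi_n'+c\Psi_n)'$ is non-negative, is supported in $[0,1/n]$, and has integral $c$. So $\nu$ is the locally uniform limit of $\nu*\nu_n/c$. Now use Proposition~\ref{prop:second} and Remark~\ref{rem:closed}.
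\end{proof}

\section{Moments and majorization}\label{sec:6}

We now combine the maximum principle with Corollary~\ref{cor:B}. A convex function on $(0,\infty)$ is bounded below on $(0,1]$, so the integrals in \eqref{eq:LW} exist in $(-\infty,\infty]$.

\begin{thm}\label{thm:conv}
Let $\Phi\colon(0,\infty)\to\R$ be convex, and let $c$ be as in \eqref{eq:c}. Then \eqref{eq:LW} holds for all unit vectors $\psi$ in each of the following cases:
\begin{itemize}
\item[\rm(a)] The distribution $x^{2+c}\Phi''(x)$ is a non-decreasing function.
\item[\rm(b)] The weight $\lambda$ is anticanonical.
\end{itemize}
Suppose, in addition, that the right hand side of \eqref{eq:LW} is finite, and that $x^{2+c}\Phi''(x)$ is strictly increasing in case {\rm(a)}, resp., that $\Phi$ is strictly convex in case {\rm(b)}. Then equality holds only for coherent vectors.
\end{thm}

\begin{proof}
{\bf Step 1:} Suppose that $\Phi$ vanishes near $0$. For a compactly supported smooth approximate identity $(\theta_n)$ on $\R$, put
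\[ \Phi_n(x):=\int_\R\Phi(e^{-s}x)\theta_n(s)\,ds. \]
These functions are smooth and convex, vanish near $0$, and converge to $\Phi$ uniformly on $[0,1]$. They satisfy (a) if $\Phi$ does. By Corollary~\ref{cor:B} and Theorem~\ref{thm:max}, \eqref{eq:LW} holds for each $\Phi_n$, hence for $\Phi$.

{\bf Step 2:} For general $\Phi$, let $\Phi^\varepsilon$ be obtained by replacing $\Phi$ on $(0,\varepsilon]$ by a supporting line at $\varepsilon$. This preserves (a). The function $\Phi^\varepsilon$ is the sum of an affine function and a function as in Step~1. For affine functions \eqref{eq:LW} is an equality, so that \eqref{eq:LW} holds for $\Phi^\varepsilon$. Since $\Phi^\varepsilon$ increases to $\Phi$ as $\varepsilon\downarrow0$, the inequality follows by monotone convergence.

{\bf Step 3:} If $\psi$ is not coherent, choose $t$ with $\max Q_\psi<t<1$. Let $\widetilde\Phi$ agree with $\Phi$ on $(0,t]$. In case (a), continue it as a $C^1$-function with $x^{2+c}\widetilde\Phi''(x)$ constant and equal to its left limit at $t$. In case (b), continue it by a supporting line at $t$. Then $\widetilde\Phi$ satisfies the hypothesis of the first part, and $\widetilde\Phi<\Phi$ on $(t,1]$. The set $\{Q_v>t\}$ has positive measure, so that
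\[ \int_G\Phi(Q_\psi)\,dg=\int_G\widetilde\Phi(Q_\psi)\,dg\leq\int_G\widetilde\Phi(Q_v)\,dg<\int_G\Phi(Q_v)\,dg.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Phi(x)=x^p$ for $p>1$ or $p_0<p<0$, and $\Phi(x)=-x^p$ for $0<p<1$. Then $x^{2+c}\Phi''(x)=|p(p-1)|x^{p+c}$. This function is strictly increasing because $p>p_0>-c$. Now apply Theorem~\ref{thm:conv}(a) and Lemma~\ref{lem:mom}.
\end{proof}

\begin{rem}[Mixed states]\label{rem:mixed}
For a density operator $T$ on $\cH$, the function $Q_T(g):=\la gv,Tgv\ra$ is a convex combination of Husimi functions of unit vectors. By convexity, \eqref{eq:LW} extends from unit vectors to density operators whenever it holds. In particular, coherent vectors also minimize the Wehrl entropy among all mixed states.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For simple $G$ this is Theorem~\ref{thm:conv}(b). We show that the validity of \eqref{eq:LW} for all convex $\Phi$ passes from $(G_1,\cH_1)$ and $(G_2,\cH_2)$ to $(G_1\times G_2,\cH_1\otimes\cH_2)$. By Step~2 above, we may assume that $\Phi$ is continuous on $[0,\infty)$. Then
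\[ \Phi_1(x):=\int_{G_2}\Phi(xQ_{v_2})\,dg_2 \]
is convex. For a unit vector $\psi\in\cH_1\otimes\cH_2$ and $g_1\in G_1$, let $\psi(g_1)\in\cH_2$ be the partial scalar product of $\psi$ with $g_1v_1$. Then
\[ Q_\psi(g_1,\cdot)=Q_{\psi(g_1)}\quad\text{and}\quad\|\psi(g_1)\|^2=Q_T(g_1), \]
where $T$ is the reduced density operator of $\psi$ on $\cH_1$. We apply \eqref{eq:LW} first for $G_2$, and then for $G_1$ in the form of Remark~\ref{rem:mixed}:
\[ \int_{G_1\times G_2}\Phi(Q_\psi)\,dg\leq\int_{G_1}\Phi_1(Q_T)\,dg_1\leq\int_{G_1}\Phi_1(Q_{v_1})\,dg_1=\int_{G_1\times G_2}\Phi(Q_{v_1\otimes v_2})\,dg. \]
The statement on equality follows as in Step~3 above.
\end{proof}

\begin{cor}[Optimal concentration]
Under the assumption of Theorem~\ref{thm:C}, let $0<t<1$, and let $E\subseteq G$ be a measurable set with the same measure as $E_t:=\{Q_v>t\}$. Then, for every unit vector $\psi$,
\[ \int_EQ_\psi\,dg\leq\int_{E_t}Q_v\,dg. \]
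\end{cor}

\begin{proof}
The left hand side is at most $t|E|+\int_G(Q_\psi-t)_+\,dg$, and the right hand side equals $t|E_t|+\int_G(Q_v-t)_+\,dg$.
\end{proof}

\begin{ex}
(a) For $G=\SU_n$ and $\cH=\bigwedge^k\C^n$, the highest weight is fundamental and the coherent vectors are the Slater determinants. So Slater determinants maximize every convex functional of the Husimi function on the Gra\ss mannian. The minimal entropy is
\[ S(v)=\sum_{i=1}^k\sum_{j=1}^{n-k}\frac1{i+j}. \]

(b) The spin and half spin representations have fundamental highest weights. Their coherent vectors are the pure spinors, that is, the pure quasi-free states of a finite fermionic system.

(c) For a simple group which is not of type $A$, the highest root is a multiple of a fundamental weight. For $\SU_n$ it satisfies $2\rho_\lambda=(n-1)\lambda$ if $n\geq3$. So Theorem~\ref{thm:C} applies to all adjoint representations.
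\end{ex}

\begin{prob}
Does \eqref{eq:LW} hold for all convex $\Phi$ if $G$ is simple and $\lambda$ is not anticanonical? By Theorem~\ref{thm:max}, it would suffice to prove \eqref{eq:B} for all $\nu$. A first case not covered by Theorem~\ref{thm:C} is the representation of $\SU_3$ with highest weight $2\omega_1+\omega_2$.
\end{prob}

\begin{prob}
Do Theorems~\ref{thm:A} and~\ref{thm:B} have analogs for all square integrable ground state representations of non-compact Lie groups? Our argument does not extend directly. The Casimir element is then indefinite, so that the corresponding trace of the second variation has no sign at a maximum.
\end{prob}

\section{Compact non-Lie groups}\label{sec:7}

Let $G$ now be any compact connected group. Since $\cH$ is finite dimensional, $L:=\pi(G)$ is a compact connected Lie group. Its center $Z$ consists of scalars. Let $G_s$ be the simply connected covering group of the commutator group of $L$. It acts irreducibly on $\cH$, and the weights and roots in Section~\ref{sec:1} are those of $G_s$.

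The functions $Q_\psi$ factor through $L/Z$, which is a quotient of both $G$ and $G_s$. So their distributions under the two Haar measures coincide. Every continuous one-parameter group of automorphisms of $G$ is given by conjugation with a one-parameter subgroup (\cite[\S7]{NR24}), and one-parameter subgroups of $L$ lift to $G$ (\cite[Ch.~9]{HM06}). Hence $G$ and $G_s$ have the same coherent vectors. Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} therefore hold for $G$. In the language of ground states, the first of them takes the following form.

\begin{cor}
Let $(\pi,\cH)$ be an irreducible unitary representation of a compact connected group $G$. A unit vector spans the minimal energy space for some continuous homomorphism $\alpha\colon\R\to\Aut(G)$ if and only if it minimizes the Wehrl entropy.
\end{cor}

\appendix

\section{Variation of volumes on Fano manifolds}\label{app:A}

A smooth positive volume form $m$ on a complex manifold is a hermitian metric on the anticanonical bundle. Its curvature is the Ricci form $\Ric(m)=-i\partial\bar\partial\log m$, computed in local holomorphic coordinates. In Proposition~\ref{prop:psh} we used the following complex analog of Pr\'ekopa's Theorem.

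\begin{thm}[Berndtsson; {\cite[Thm.~1.2]{Be09}, \cite[Thm.~1.1]{Be15}}]\label{thm:bern}
Let $M$ be a Fano manifold with a smooth positive volume form $m$, and let $U\subseteq\C$ be open. If $h\colon U\times M\to\R$ is smooth and $\Ric(m)+i\partial\bar\partial h\geq0$ on $U\times M$, then
\[ z\mapsto-\log\int_Me^{-h(z,\cdot)}\,dm \]
is subharmonic on $U$.
\end{thm}

\end{document}
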